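# Mahler's problem for every alphabet, and a rank-one transformation with Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A\subset\mathbb C$ be finite. We show that the largest Mahler measure of a polynomial with $N$ coefficients from $\mathcal A$ is $(\rho+o(1))\sqrt N$, where $\rho$ is the radius of the smallest disc containing $\mathcal A$. We also solve this problem when the frequencies of the letters are prescribed. In particular, polynomials with coefficients $0,1$ can be asymptotically flat, which answers a question of Bourgain. We then show that their exponents can be taken to be a small perturbation of an arithmetic progression. As a consequence, there is a rank-one transformation of a probability space with simple Lebesgue spectrum.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to the nearest integer. We identify a polynomial $P(z)$ with the function $P(e(t))$ on $\mathbb T$. Its Mahler measure satisfies
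$$M(P)=\exp\int_{\mathbb T}\log|P|\ \le\ \|P\|_1\ \le\ \|P\|_2 .$$
Mahler's problem asks how large $M(P)$ can be when the coefficients are restricted.

### Previous results

**Unimodular coefficients and signs.** For unimodular coefficients, Beller and Newman [BN] showed that $M(P)/\|P\|_2$ can tend to $1$, and Kahane [Ka] constructed ultraflat polynomials.

For coefficients $\pm1$, Erdélyi [E] proved that the ratio tends to $\sqrt{2/e}=0.857\ldots$ along the Rudin–Shapiro polynomials. Mossinghoff [Mo] raised the record above $0.95$, and Bober, Klurman and Shala [BKS] raised it above $0.954$. Balister, Bollobás, Morris, Sahasrabudhe and Tiba [BBMST] obtained flatness up to constant factors. In 2026 OpenAI [O] released a construction of ultraflat polynomials with coefficients $\pm1$, which gives the limit $1$; see the account in [eA3].

**Zeros and ones.** Bourgain [B] asked whether $\|P\|_1/\|P\|_2$ can be arbitrarily close to $1$ when $P$ is a sum of $n\ge2$ distinct monomials. For large $n$, the best established bound I know is Aistleitner's $\sqrt\pi/2=0.886\ldots$ [A]. Converting a flat $\pm1$ polynomial into a $0,1$ polynomial gives only $1/\sqrt2$.

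El Abdalaoui [eA1, eA2] has claimed a positive answer using Singer sets, with an application to transformations of infinite measure spaces. The argument in [eA2, §2] uses the identity $c_{q-l}=c_{-l}$ for aperiodic autocorrelations, which fails for the Singer set $\{0,1,3\}$ modulo $7$. I have not verified [eA1].

**Rank one.** Bourgain's question comes from ergodic theory. Let $T$ be an invertible measure-preserving transformation of a standard probability space.

- $T$ has *rank one* if there are towers of disjoint sets $B_n,TB_n,\dots,T^{h_n-1}B_n$ such that every measurable set is approximated, as $n\to\infty$, by unions of levels of the $n$th tower.
- $T$ has *simple Lebesgue spectrum* if, for some $f$, the functions $f\circ T^n$ ($n\in\mathbb Z$) form an orthonormal basis of the mean-zero subspace of $L^2$.

It is a long-standing question whether every rank-one transformation has singular spectrum; see [B], [KR] and [P, Question 9]. Singularity is known for Ornstein's random examples [B], and when the cutting parameters satisfy $\sum N_n^{-2}=\infty$ [KR], among other classes.

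Banach's problem asks for any transformation with simple Lebesgue spectrum. The release [O] contains such a diffeomorphism of the three-torus. I know of no claim that it has rank one.

### New results

**Theorem 1.** *Let $\mathcal A\subset\mathbb C$ be finite, and let $\nu$ be a probability measure on $\mathcal A$ with variance $\sigma^2>0$. There are polynomials $P_N=\sum_{k<N}a_{k,N}z^k$ with $a_{k,N}\in\mathcal A$, whose coefficient distributions tend to $\nu$, such that*
$$\big\|\,|P_N|/\sqrt N-\sigma\big\|_1\to0\qquad\text{and}\qquad M(P_N)/\sqrt N\to\sigma .$$
*No sequence with limiting distribution $\nu$ has $\limsup M(P_N)/\sqrt N>\sigma$. If $\rho$ is the radius of the smallest closed disc containing $\mathcal A$, then*
$$\max_{a_0,\dots,a_{N-1}\in\mathcal A}M\Big(\sum_{k<N}a_kz^k\Big)=(\rho+o(1))\sqrt N .$$

For example, the maximum is asymptotic to $\sqrt N$ for the $q$th roots of unity, for every $q\ge2$. For coefficients $0,1$ with a proportion $p$ of ones, we get $M(P_N)/\|P_N\|_2\to\sqrt{1-p}$. Taking $p$ small answers Bourgain's question, even with the Mahler measure in place of the $L^1$ norm.

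To build a rank-one transformation of a *finite* measure space, we need flat $0,1$ polynomials whose exponents are almost equally spaced.

**Theorem 2.** *For every $\varepsilon\in(0,1)$ there is an integer $D\geq 1$ such that, for all large $N$, there are $s_0,\dots,s_{N-1}\in\{0,\dots,D-1\}$ with the following property. For every integer $\ell>D$, the polynomial*
$$P(z)=\frac1{\sqrt N}\sum_{k<N}z^{k\ell+s_k}$$
*satisfies $\big\||P|^2-1\big\|_1\le\varepsilon$. Moreover, for every polynomial $Q$ of degree less than $\ell-D$,*
$$\int_{\|t\|\ge\varepsilon}|Q|^2\,\big||P|^2-1\big|\,dt\le\varepsilon\|Q\|_2^2 .\tag{1}$$

**Theorem 3.** *There is a rank-one transformation of a probability space with simple Lebesgue spectrum.*

This transformation is mixing, by the Riemann–Lebesgue lemma. Mixing rank-one transformations have minimal self-joinings [Ki], so it has no nontrivial factors and commutes only with its powers.

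### Method and credit

All three theorems come from one transference principle, Theorem 4. It produces a single sequence $b_k\in\mathbb T$ for which the Fourier transforms of all the sequences $e(jb_k)$, $0<|j|\le J$, have prescribed heights and a prescribed pattern of disjoint supports.

Quadratic phases are classical in this subject. The plan of sampling a function on a torus along quadratic phases, spreading non-parallel modes separately, and packing the resulting frequency intervals is, as I understand it, the plan of [O]. The ingredients added here are:

- a packing with prescribed overlaps, obtained by interval colouring and the Chinese remainder theorem;
- the passage to arbitrary functions on the circle;
- the tiling of Section 4, which flattens a continuum of functions at once;
- the weighted estimate (1).

The description of rank-one spectra by Riesz products is standard [B, CN, KR]. No result of [O] is used. The theorems give no rate of convergence and do not assert flatness in the supremum norm.

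## 2. The transference theorem

We write $|E|$ for the Haar measure of $E$, and $x_+=\max(x,0)$. For a sequence $(x_k)_{0\le k<N}$ put
$$\mathcal F[x_k](\theta)=N^{-1/2}\sum_{k<N}x_ke(-k\theta).$$
An *array* in a torus is a choice, for every $N$, of points $y_0,\dots,y_{N-1}$, which may depend on $N$. It is *equidistributed* if its empirical measures converge weakly to Haar measure. In that case Parseval's identity gives
$$\|\mathcal F[\phi(y_k)]\|_2\to\|\phi\|_2\quad\text{for every Riemann integrable }\phi.\tag{2}$$

Fix $J\ge1$ and Borel sets $E_j\subset\mathbb T^2$, for $0<|j|\le J$, with $E_{-j}=-E_j$. A trigonometric polynomial
$$\psi(x)=\sum_{j\in Z}c_je(jx),\qquad Z\subset\{\pm1,\dots,\pm J\},$$
is called **admissible** if the sets $E_j$ ($j\in Z$) are pairwise disjoint and $|c_j|^2\le|E_j|$ for all $j\in Z$.

**Theorem 4.** *For every $\varepsilon>0$ there is an equidistributed array $(b_k)$ in $\mathbb T$ such that, for all large $N$ and simultaneously for all admissible $\psi$,*
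$$\big\|\big(|\mathcal F[\psi(b_k)]|-1\big)_+\big\|_2\le\varepsilon .$$

### 2.1. One quadratic phase

Completing the square and using the Fresnel integral, we have
$$\sqrt\Lambda\,\Big|\int_0^1e\big(\Lambda(x^2/2-\tau x)\big)dx\Big|=\Big|\int_{-\tau\sqrt\Lambda}^{(1-\tau)\sqrt\Lambda}e(u^2/2)\,du\Big|\longrightarrow1\tag{3}$$
as $\Lambda\to\infty$, uniformly for $\tau$ in compact subsets of $(0,1)$.

**Lemma 5.** *Fix $x\in\mathbb R$ and $0<|\lambda|\le1/2$. Let $\Gamma\subset\mathbb T$ be the arc $\{x+\tau\lambda:0\le\tau\le1\}$. As $L\to\infty$, the function*
$$f_L(\theta)=L^{-1/2}\Big|\sum_{0\le n<L}e\Big(nx+\frac{\lambda n^2}{2L}-n\theta\Big)\Big|$$
*converges in $L^2(\mathbb T)$ to $f=|\lambda|^{-1/2}1_\Gamma$.*

*Proof.* Let $\theta=x+\tau\lambda$ with $0<\tau<1$. The derivative of the phase in $n$ is monotone and has modulus at most $1/2$. So the sum equals the corresponding integral up to $O(1)$ [T, Lemma 4.8], and (3) gives $f_L(\theta)\to f(\theta)$. By Fatou's lemma, $\liminf\int f_Lf\ge1$. Since $\|f_L\|_2=\|f\|_2=1$, the lemma follows. ∎

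### 2.2. Non-parallel frequencies

A vector in $\mathbb Z^d$ is *primitive* if its coordinates have greatest common divisor $1$.

**Proposition 6.** *Let $A\subset\mathbb Z^d$ be a finite set of primitive vectors, no two of them parallel. Let $E_a\subset\mathbb T^2$ ($a\in A$) be Borel sets of positive measure, and let $\delta>0$. There are an odd measurable map $g:\mathbb T\to\mathbb T^2$ and an equidistributed array $(y_k)$ in $\mathbb T^d$ such that, for every $a\in A$,*
$$|\mathcal F[e(a\cdot y_k)]|\le(1+\delta)^2|E_a|^{-1/2}\,1_{E_a}\circ g+o_{L^2}(1)\qquad(N\to\infty).\tag{4}$$

*Proof.* **Step 1: a measure with controlled marginals.**

Divide $(0,1/2)$ into $R$ equal open intervals. Call these intervals and their negatives *cells*. On the cells in $(0,1/2)$, let $g_0$ take constant values that are independent and uniformly distributed in $\mathbb T^2$. Extend $g_0$ to an odd function on $\mathbb T$, equal to $0$ at the endpoints of the cells.

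If $x_1,\dots,x_r\in\mathbb T$ are irrational and distinct up to sign, then for all large $R$ the values $g_0(x_i)$ are independent and uniform.

For $t\in\mathbb T^d$ put
$$f_a=|E_a|^{-1}1_{E_a}\circ g_0,\qquad W(t)=\prod_{c\in A}f_c(c\cdot t),\qquad W_a(t)=\prod_{c\in A\setminus\{a\}}f_c(c\cdot t).$$
These functions are bounded independently of $R$. Since $a$ is primitive, $K_a=\{u\in\mathbb T^d:a\cdot u=0\}$ is a connected subtorus. Let
$$V_a(t)=\int_{K_a}W_a(t+u)\,du .$$
This is the conditional expectation of $W_a$ given $a\cdot t$.

Each $c\in A\setminus\{a\}$ defines a nontrivial character of $K_a$. Hence the characters $c\cdot t$ and $c\cdot(t+u)$, for $c\ne a$, of the connected group $\mathbb T^d\times K_a$ are nontrivial and distinct up to sign. For almost every $(t,u)$, their values are therefore irrational and distinct up to sign. Bounded convergence gives, as $R\to\infty$,
$$\mathbb E\int V_a^2=\int_{\mathbb T^d}\int_{K_a}\mathbb E\big[W_a(t)W_a(t+u)\big]\,du\,dt\longrightarrow1 .$$
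In the same way $\mathbb E\int V_a\to1$ and $\mathbb E\int W\to1$. In particular, $\mathbb E\|V_a-1\|_2^2\to0$.

Let $W'$ equal $W$ where $V_a\le1+\delta$ for all $a$, and $0$ elsewhere. Then $\mathbb E\int W'\to1$. Fix $R$ and a realization of $g_0$ with $\int W'>1/(1+\delta)$. The image of $W'dt$ under $t\mapsto a\cdot t$ has density at most $(1+\delta)/|E_a|$.

Choose $v\in\mathbb R^d$ with rationally independent coordinates, and put $\lambda_a=a\cdot v\ne0$. Delete from $W'dt$ all $t$ for which some $a\cdot t$ is within distance $|\lambda_a|$ of an endpoint of a cell. If $v$ is small enough, then all $|\lambda_a|\le1/2$ and the remaining mass still exceeds $1/(1+\delta)$. After normalizing, we obtain a probability measure $\mu$ with two properties.

* (a) For every arc $I$ and every $a$, we have $\mu\{t:a\cdot t\in I\}\le(1+\delta)^2|I|/|E_a|$.
* (b) For $\mu$-almost every $t$ and every $a$, the arc $I_a(t)=\{a\cdot t+\tau\lambda_a:0\le\tau\le1\}$ lies in a single cell, and $g_0\in E_a$ on that cell.

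**Step 2: separating the arcs.**

For each $c\in A$ choose $u_c\in\mathbb Z^d$ with $c\cdot u_c=0$ and $a\cdot u_c\ne0$ for all $a\in A\setminus\{c\}$. This is possible because no two vectors of $A$ are parallel.

Sample $t_0,\dots,t_{H-1}$ independently from $\mu$. By (a) and the Glivenko–Cantelli theorem, for all large $H$ there is a sample satisfying (b) such that, for each $a$, no point lies in more than
$$X_a=(1+\delta)^3H|\lambda_a|/|E_a|$$
of the arcs $I_a(t_h)$. By the prime number theorem, for large $H$ we can also choose distinct odd primes
$$p_a\in[X_a,(1+\delta)X_a]\qquad(a\in A),\tag{5}$$
all larger than $\max_{a,c}|a\cdot u_c|$. Fix $H$, the sample and the primes.

For fixed $a$, the arcs $I_a(t_h)$ avoid $0$, so we may regard them as intervals in $(0,1)$. Colour them greedily in the order of their left endpoints. This gives colours $\chi_a(h)\in\mathbb Z/p_a\mathbb Z$ such that intervals of the same colour are disjoint.

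Each $a$ is primitive, so the Chinese remainder theorem gives lifts $\tilde t_h\in\mathbb R^d$ of $t_h$ with
$$\lfloor a\cdot\tilde t_h\rfloor\equiv\chi_a(h)\pmod{p_a}\qquad\text{for all }a\in A .$$
The real intervals $\tilde I_{a,h}=\{a\cdot\tilde t_h+\tau\lambda_a:0\le\tau\le1\}$ contain no integer. For fixed $a$ they are pairwise disjoint modulo $p_a$: different colours are separated by their integer parts, and equal colours by their fractional parts.

Put $\Pi=\prod_ap_a$, $q_a=\Pi/p_a$ and $g(\theta)=g_0(\Pi\theta)$. For fixed $a$, the arcs
$$\Gamma_{h,r}=(\tilde I_{a,h}+rp_a)/\Pi\pmod1,\qquad0\le h<H,\quad0\le r<q_a,$$
are then pairwise disjoint. By (b), $g\in E_a$ on each of them.

**Step 3: the array.**

Let $L=\lfloor N/H\rfloor$. For $0\le h<H$ and $0\le n<L$, define
$$y_{hL+n}=\frac{n\,\tilde t_h}{\Pi}+\frac{n^2v}{2L\Pi}+n^2\sum_{c\in A}\frac{u_c}{p_c}\pmod{\mathbb Z^d}.$$
Set the remaining terms, fewer than $H$ of them, equal to $0$.

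Fix $a\in A$. By the choice of the $u_c$ and $p_c$, we have $\sum_ca\cdot u_c/p_c=m_a/q_a$, where $m_a$ is coprime to the odd number $q_a$. The evaluation of quadratic Gauss sums gives
$$e(m_an^2/q_a)=\sum_{0\le r<q_a}\omega_re(rn/q_a),\qquad|\omega_r|=q_a^{-1/2}.$$
Therefore
$$e(a\cdot y_{hL+n})=\sum_{0\le r<q_a}\omega_r\,e\Big(n\,\frac{a\cdot\tilde t_h+rp_a}{\Pi}+\frac{\lambda_a}{\Pi}\,\frac{n^2}{2L}\Big).$$
Apply Lemma 5 to each of the finitely many pairs $(h,r)$. Since $L/N\le1/H$, we get
$$|\mathcal F[e(a\cdot y_k)]|\le\Big(\frac{\Pi}{Hq_a|\lambda_a|}\Big)^{1/2}\sum_{h,r}1_{\Gamma_{h,r}}+o_{L^2}(1).$$
By Step 2, the sum of indicators is at most $1_{E_a}\circ g$. By (5), the factor in front is at most $(1+\delta)^2|E_a|^{-1/2}$. This proves (4).

It remains to check equidistribution. Let $a$ now be any nonzero vector in $\mathbb Z^d$. In a given block, restrict $n$ to a residue class, $n=n_0+\Pi i$. Modulo $1$, the phase $a\cdot y_{hL+n}$ is a quadratic polynomial in $i$ with second derivative $\Pi(a\cdot v)/L$, and $a\cdot v\neq0$. Van der Corput's second derivative test [T, Theorem 5.9] bounds the corresponding exponential sum by $O(\sqrt L)$, with a constant independent of $L$. Hence $\sum_ke(a\cdot y_k)=o(N)$, and Weyl's criterion applies. ∎

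### 2.3. Proof of Theorem 4

We may ignore the indices $j$ with $|E_j|=0$. The frequencies $1,\dots,J$ are parallel, so we first replace them by non-parallel ones.

Let $\delta>0$. Define a continuous measure-preserving map $\Theta:\mathbb T^{m+1}\to\mathbb T$ by
$$\Theta(x_0,\dots,x_m)=x_0+\sum_{i=1}^m\cos2\pi x_i\pmod1 .$$
For $1\le j\le J$, let $\gamma_j(n)$ be the Fourier coefficients of $e(j\cos2\pi x)$. For a prime $p$, the function $\cos2\pi(x+1/p)-\cos2\pi x$ is continuous and nonconstant. So $e(j\cos2\pi x)$ is not $1/p$-periodic, and
$$\sum_{n:\,p\mid n}|\gamma_j(n)|^2<1 .$$
The frequencies of $e(j\Theta)$ have the form $(j,n_1,\dots,n_m)$, with coefficients $\prod_i\gamma_j(n_i)$. The squared moduli of the coefficients at non-primitive frequencies sum to at most
$$\sum_{p\mid j}\Big(\sum_{n:\,p\mid n}|\gamma_j(n)|^2\Big)^m ,$$
which tends to $0$ as $m\to\infty$.

We can therefore fix $m$ and finite sets $A_j$ of primitive vectors with first coordinate $j$ such that
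$$\Big\|e(j\Theta(x))-\sum_{a\in A_j}\gamma_ae(a\cdot x)\Big\|_2<\delta\qquad(1\le j\le J).$$
Here the $\gamma_a$ are nonzero Fourier coefficients of $e(j\Theta)$, so $\sum_{a\in A_j}|\gamma_a|^2\le1$. Distinct primitive vectors with positive first coordinates are not parallel.

For each $j$, choose pairwise disjoint Borel sets $E_a\subset E_j$ ($a\in A_j$) with $|E_a|=|\gamma_a|^2|E_j|$. Apply Proposition 6 to $A=\bigcup_jA_j$, and put $b_k=\Theta(y_k)$. This array is equidistributed.

We have $|\gamma_a||E_a|^{-1/2}=|E_j|^{-1/2}$ for $a\in A_j$. So (2) and (4) give, for large $N$,
$$|\mathcal F[e(jb_k)]|\le(1+\delta)^2|E_j|^{-1/2}1_{E_j}\circ g+r_j,\qquad r_j\ge0,\quad\|r_j\|_2\le\delta .$$
The same bound holds for $-j$. Indeed, $|\mathcal F[e(-jb_k)](\theta)|=|\mathcal F[e(jb_k)](-\theta)|$, the map $g$ is odd, and $E_{-j}=-E_j$.

If $\psi$ is admissible, it follows that
$$|\mathcal F[\psi(b_k)]|\le(1+\delta)^2\sum_{j\in Z}1_{E_j}\circ g+\sum_jr_j\le(1+\delta)^2+\sum_jr_j .$$
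Choosing $\delta$ with $(1+\delta)^2-1+2J\delta\le\varepsilon$ completes the proof. ∎

**Corollary 7.** *Let $\Phi$ be a uniformly bounded family of step functions on $\mathbb T$, all constant on the pieces of one finite partition into intervals. Suppose that each $\phi\in\Phi$ has $\|\phi\|_2=1$ and lies within $L^2$ distance $\varepsilon>0$ of an admissible polynomial. Then there is an equidistributed array $(b_k)$ such that, for all large $N$ and simultaneously for all $\phi\in\Phi$,*
$$\big\||\mathcal F[\phi(b_k)]|^2-1\big\|_1\le9\varepsilon .$$

*Proof.* Take the array of Theorem 4. Let $\psi$ be the admissible approximation to $\phi$, and put $f=|\mathcal F[\phi(b_k)]|$.

The functions $\phi$ and $\phi-\psi$ are linear combinations, with bounded coefficients, of finitely many fixed Riemann integrable functions. So (2) holds for them uniformly. This gives $\|f\|_2=1+o(1)$ and $\|(f-1)_+\|_2\le2\varepsilon+o(1)$. Hence
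$$\|f^2-1\|_1=2\int(f^2-1)_++1-\|f\|_2^2\le2\|(f-1)_+\|_2\|f+1\|_2+o(1)\le8\varepsilon+o(1).\qquad∎$$

## 3. Mahler's problem: proof of Theorem 1

**Upper bounds.** Let $\mathcal D_N=\sum_{k<N}z^k$, so that $\|\mathcal D_N\|_1=O(\log N)$. For any fixed $w\in\mathbb C$,
$$M\Big(\sum_{k<N}a_kz^k\Big)\le\Big\|\sum_{k<N}a_kz^k\Big\|_1\le\Big(\sum_{k<N}|a_k-w|^2\Big)^{1/2}+O(\log N).$$
The two upper bounds follow by taking $w$ to be the mean of $\nu$, or the centre of the smallest disc containing $\mathcal A$.

That centre lies in the convex hull of the points of $\mathcal A$ on the boundary circle. So some $\nu$ has $\sigma=\rho$, and it remains only to construct $P_N$ for a given $\nu$.

**Flatness.** Let $w$ be the mean of $\nu$. Choose an even step function $\phi_0:\mathbb T\to\mathcal A$ with distribution $\nu$, and put $\phi=(\phi_0-w)/\sigma$. Its Fourier coefficients satisfy
$$c_0=0,\qquad c_{-j}=c_j,\qquad\sum_{j\ge1}|c_j|^2=\tfrac12 .$$
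Choose disjoint open intervals $I_j\subset(0,1/2)$ of lengths $|c_j|^2$. Put $E_j=I_j\times\mathbb T$ and $E_{-j}=-E_j$. For every $J$, the $J$th Fourier partial sum of $\phi$ is admissible.

Apply Corollary 7, letting $\varepsilon\to0$ slowly as $N\to\infty$. We obtain polynomials $P_N=\sum_k\phi_0(b_k)z^k$ whose coefficient distributions tend to $\nu$, and for which
$$|P_N-w\mathcal D_N|^2/N\to\sigma^2\quad\text{in }L^1 .$$
Hence $|P_N|/\sqrt N\to\sigma$ in $L^1$.

**The logarithm.** As in [E], we must still control the points where $|P_N|$ is very small. We do this by changing a few coefficients at random.

After scaling $\mathcal A$, assume that all nonzero letters, and all differences of distinct letters, have modulus at least $1$. Below, $C$ denotes constants depending only on $\mathcal A$ and $\nu$.

Fix distinct letters $a,a'$ and a small $\delta>0$, and let $n=\lceil\delta N\rceil$. Replace the first $n$ coefficients of $P_N$ by independent uniform choices from $\{a,a'\}$. Call the result $\tilde P$, and put $f=|\tilde P|/(\sigma\sqrt N)$. By Parseval's identity, for large $N$ every outcome satisfies
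$$\|f-1\|_1\le C\sqrt\delta<1.\tag{6}$$
In particular $\tilde P\neq0$. Define
$$p(r)=\int_{\mathbb T}\mathbb P\big(|\tilde P(e(t))|<r\big)\,dt .$$

The Erdős–Littlewood–Offord inequality [Er] says that if $x_1,\dots,x_m$ are real and $|x_i|\ge1$, then a random sum $\sum\pm x_i$ lies in a given open interval of length $2$ with probability $O(m^{-1/2})$. Applying it to real or imaginary parts gives
$$p(r)\le C\max(1,r)/\sqrt n.\tag{7}$$

For very small $r$ we use an elementary bound. Let $S\ne0$ be a polynomial of degree at most $m$ whose leading coefficient has modulus at least $1$, and let $r\le1$. Any point where $|S|<r$ is within $r^{1/m}$ of a root. Thus
$$|\{t:|S(e(t))|<r\}|\le m\,r^{1/m}.\tag{8}$$

Let $1\le m\le n$ and $r\le1/2$. By (8), outside a set of $t$ of measure at most $m3^m(2r)^{1/m}$, every nonzero polynomial of degree less than $m$ with coefficients in $\{0,\pm1\}$ has modulus at least $2r$. For such $t$, once the other coefficients are fixed, at most one choice of the first $m$ coefficients gives $|\tilde P|<r$. Therefore
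$$p(r)\le2^{-m}+m3^m(2r)^{1/m}.$$
Taking $m=\lfloor\sqrt u/2\rfloor$ gives
$$p(e^{-u})\le6\cdot2^{-\sqrt u/2}\qquad(4\le u\le n^2).$$
For $u>n^2$, we apply (8) to $\tilde P$ itself and get $p(e^{-u})\le Ne^{-u/N}$. The integral of this bound over $u>n^2$ tends to $0$. By (7) and dominated convergence,
$$\int_0^1p(r)\frac{dr}r=\int_0^\infty p(e^{-u})\,du\longrightarrow0\qquad(N\to\infty).$$
Using (7) again for $r\ge1$, we obtain
$$\mathbb E\int\log^+\frac\delta f=\int_0^{\delta\sigma\sqrt N}p(r)\frac{dr}r\le C\sqrt\delta+o(1).\tag{9}$$

For $\delta\le1/2$, convexity gives
$$\log^+(1/f)\le2\log(1/\delta)\,|1-f|+\log^+(\delta/f).$$
By (6) and (9), for large $N$ some outcome therefore has $\int\log f\ge-C\sqrt\delta\log(1/\delta)$. Letting $\delta\to0$ slowly as $N\to\infty$ proves Theorem 1. ∎

## 4. Perturbed progressions: proof of Theorem 2

We first find a bounded integer sequence $(s_k)$ such that $e(\alpha s_k)$ has a flat Fourier transform for every $\alpha$ away from $0$.

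**Proposition 8.** *For every $\eta\in(0,1/4)$ there is an integer $K$ such that, for all large $N$, there are $s_0,\dots,s_{N-1}\in\{0,\dots,K\}$ for which the function*
$$G(\alpha,\theta)=N^{-1/2}\sum_{k<N}e(\alpha s_k+k\theta)$$
*satisfies*
$$\int_{\mathbb T}\big||G(\alpha,\theta)|^2-1\big|\,d\theta\le9\eta\qquad\text{whenever }\|\alpha\|\ge\eta .$$

*Proof.* We will choose a large integer $B$, then a small $\kappa\in(0,1/B)$, and then a large integer $X$. For $0\le x<1$ put
$$S(x)=X(x+\kappa x^2/2),\qquad s(x)=\lfloor S(x)\rfloor .$$
We construct one family $(E_j)$ for which every function $e(\alpha s)$ with $\|\alpha\|\ge\eta$ is within $\eta$ of an admissible polynomial. Corollary 7 then gives the proposition, with $s_k=s(b_k)$ and $K=2X$.

**Step 1: expanding the floor function.** Put
$$c(\beta)=\int_0^1e(-\beta u)\,du,\qquad w(\beta)=|c(\beta)|^2=\Big(\frac{\sin\pi\beta}{\pi\beta}\Big)^2 .$$
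The Fourier series of the periodic function $e(\alpha\lfloor u\rfloor-\alpha u)$ gives
$$e(\alpha\lfloor u\rfloor)=\sum_{\beta\in\alpha+\mathbb Z}c(\beta)e(\beta u),\qquad\sum_{\beta\in\alpha+\mathbb Z}w(\beta)=1,$$
with convergence in $L^2$ of each unit interval.

Let $\mathcal B_\alpha=(\alpha+\mathbb Z)\cap[-B,B]$. Since $S'\ge X$ and $0\le S<2X$, the substitution $u=S(x)$ gives
$$\Big\|e(\alpha s)-\sum_{\beta\in\mathcal B_\alpha}c(\beta)e(\beta S)\Big\|_2^2\le2\sum_{\beta\in\alpha+\mathbb Z,\ |\beta|>B}w(\beta)\le(\eta/3)^2.\tag{10}$$
We fix $B$ so that the last inequality holds for all $\alpha$.

**Step 2: the sets $E_j$.** Define the open interval
$$R(\beta)=\Big(-\tfrac12+\sum_{n\ge1}w(\beta-n),\ \ \tfrac12-\sum_{n\ge1}w(\beta+n)\Big)\subset\big(-\tfrac12,\tfrac12\big),$$
and regard it as a subset of $\mathbb T$. It has length $w(\beta)$, its endpoints are continuous in $\beta$, and $R(-\beta)=-R(\beta)$. The right endpoint of $R(\beta)$ is the left endpoint of $R(\beta+1)$. So the intervals $R(\beta)$, $\beta\in\alpha+\mathbb Z$, are pairwise disjoint.

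Let $\mathcal B=\{\beta\in[-B,B]:\|\beta\|\ge\eta\}$. This set is compact, and $w$ has a positive minimum on it. For positive $\beta\in\mathcal B$ put
$$Z(\beta)=\{j\in\mathbb Z:\ \beta X\le j,\ \ j+1\le(1+\kappa)\beta X\},\qquad Z(-\beta)=-Z(\beta).$$
Write $\Lambda_\beta=\kappa|\beta|X$. Then $\#Z(\beta)\le\Lambda_\beta$, and
$$Z(\beta)\cap Z(\beta')\ne\emptyset\quad\Longrightarrow\quad|\beta-\beta'|\le\kappa B<1.\tag{11}$$

For $j\ge1$, let $C_j$ be the image in $\mathbb T$ of the open interval
$$\Big(\frac{\log j}{\log(1+\kappa)},\ \frac{\log(j+1)}{\log(1+\kappa)}\Big),$$
and let $C_{-j}=-C_j$. For $\beta>0$ and $j\in Z(\beta)$, these intervals are disjoint and lie in one interval of length $1$. Hence, for every $\beta\in\mathcal B$, the arcs $C_j$ with $j\in Z(\beta)$ are pairwise disjoint, and they satisfy
$$|C_j|\ge\frac1{\kappa(|j|+1)}\ge\frac1{(1+\kappa)\Lambda_\beta}.$$

For $0<|j|\le J=2BX$ define
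$$R_j=\bigcap_{\beta\in\mathcal B:\ j\in Z(\beta)}R(\beta),\qquad E_j=R_j\times C_j,$$
with $R_j=\emptyset$ if there is no such $\beta$. Then $E_{-j}=-E_j$.

By (11) and uniform continuity of the endpoints, $|R_j|\ge w(\beta)-o(1)$ as $\kappa\to0$. This is uniform in $X$, in $\beta\in\mathcal B$ and in $j\in Z(\beta)$. So we can fix $\kappa$, independently of $X$, such that
$$|E_j|\ge(1-\eta/3)^2\,w(\beta)/\Lambda_\beta\qquad(\beta\in\mathcal B,\ j\in Z(\beta)).\tag{12}$$

**Step 3: admissible approximations.** For $\beta\in\mathcal B$ let
$$\phi_\beta(x)=\Lambda_\beta^{-1/2}\sum_{j\in Z(\beta)}\zeta_{\beta,j}\,e(jx),$$
where $\zeta_{\beta,j}$ has modulus $1$ and the same argument as the $j$th Fourier coefficient of $e(\beta S)$. Then $\|\phi_\beta\|_2\le1$.

For $\beta>0$ and $j=\beta X+\tau\Lambda_\beta$, that Fourier coefficient equals
$$\int_0^1e\big(\Lambda_\beta(x^2/2-\tau x)\big)dx .$$
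The case $\beta<0$ is the complex conjugate. Since $\Lambda_\beta\ge\kappa\eta X$, formula (3) shows that $\langle e(\beta S),\phi_\beta\rangle\ge1-o(1)$ as $X\to\infty$, uniformly in $\beta\in\mathcal B$. We can therefore fix $X$ so that
$$\|e(\beta S)-\phi_\beta\|_2\le\frac{\eta}{3(2B+1)}\qquad(\beta\in\mathcal B).\tag{13}$$

Now let $\|\alpha\|\ge\eta$, so that $\mathcal B_\alpha\subset\mathcal B$, and put
$$\psi_\alpha=(1-\eta/3)\sum_{\beta\in\mathcal B_\alpha}c(\beta)\phi_\beta .$$
By (11), the frequency sets $Z(\beta)$ in this sum are disjoint. The corresponding sets $E_j$ are also pairwise disjoint: their first factors separate different values of $\beta$, and their second factors separate different $j\in Z(\beta)$. Together with (12), this shows that $\psi_\alpha$ is admissible.

Finally, $\|\sum_{\beta\in\mathcal B_\alpha} c(\beta)\phi_\beta\|_2\le1$ by orthogonality. Combining this with (10) and (13) gives $\|e(\alpha s)-\psi_\alpha\|_2\le\eta$. ∎

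**Proof of Theorem 2.** Apply Proposition 8 with $\eta=\varepsilon/28$. The polynomial in Theorem 2 is $P(e(t))=G(t,\ell t)$. Write
$$G(\alpha,\theta)=\sum_{m=0}^Ke(m\alpha)G_m(\theta),\qquad\Psi=1+\sum_{m=0}^K|G_m|^2,\qquad\Delta=\big||G|^2-1\big| .$$
By Parseval's identity, $\int\Psi=2$.

By Cauchy–Schwarz, both $\Delta(\alpha,\theta)$ and its Lipschitz constant in $\alpha$ are at most $C_K\Psi(\theta)$, where $C_K$ depends only on $K$. Also, if $\|t\|\ge2\eta$ and $\|\alpha\|<\eta$, then $\|t-\alpha\|\ge\eta$. Hence, for all $t,\alpha,\theta$,
$$1_{\|t\|\ge2\eta}\,\Delta(t,\theta)\le1_{\|\alpha\|\ge\eta}\,\Delta(\alpha,\theta)+C\|t-\alpha\|\,\Psi(\theta),\tag{14}$$
where $C=C_K/\eta$ is independent of $N$.

Let $F_D$ be the Fejér kernel of degree $D$. Choose $D>K$ so large that $2C\int\|x\|F_D(x)\,dx\le\eta$. This choice is independent of $N$.

If $V$ is a trigonometric polynomial with frequencies in $(-\ell,\ell)$ and $\varphi$ is integrable, then
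$$\int V(t)\varphi(\ell t)\,dt=\int V\cdot\int\varphi .$$
When $\deg Q<\ell-D$, this applies both to $V=|Q|^2$ and to $V(t)=|Q(e(t))|^2F_D(t-\alpha)$.

Put $\theta=\ell t$ in (14), multiply by $|Q(e(t))|^2F_D(t-\alpha)$, and integrate in $t$ and $\alpha$. On the right, integrate the first term first in $t$, and the second term first in $\alpha$. This yields
$$\int_{\|t\|\ge2\eta}|Q|^2\big||P|^2-1\big|\,dt\le\Big(9\eta+2C\int\|x\|F_D(x)\,dx\Big)\|Q\|_2^2\le10\eta\|Q\|_2^2,$$
which implies (1). Taking $Q=1$ and using $\|P\|_2=1$, we also get
$$\big\||P|^2-1\big\|_1=2\int(1-|P|^2)_+\le2(10\eta+4\eta)=\varepsilon.\qquad∎$$

## 5. Lebesgue spectrum: proof of Theorem 3

**The transformation.** For $n\ge1$, let $D_n$ be the integer given by Theorem 2 for $\varepsilon=2^{-n}$. Choose $N_n\ge2^{n+1}D_{n+1}$ large enough for that theorem to apply, and let $s_{n,k}$ ($0\le k<N_n$) be the resulting integers. Put
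$$h_1=1,\qquad\ell_n=h_n+D_n,\qquad h_{n+1}=N_n\ell_n,\qquad P_n(z)=N_n^{-1/2}\sum_{k<N_n}z^{k\ell_n+s_{n,k}}.$$

We build $T$ by cutting and stacking. The first tower is a single interval. Given the $n$th tower, of height $h_n$, cut it into $N_n$ columns of equal width. Add $s_{n,k}$ new intervals below the $k$th column and $D_n-s_{n,k}$ new intervals above it. Stack the columns in order, to form a tower of height $h_{n+1}$. In every tower, $T$ translates each level except the top one onto the next.

At step $n$ the total length is multiplied by $1+D_n/h_n$. For $n\ge2$ we have $D_n/h_n\le D_n/N_{n-1}\le2^{-n}$. So the total length is finite, and we normalize it to be $1$.

The widths of the levels tend to $0$. Hence $T$ is defined almost everywhere, and it is invertible and measure-preserving. The towers exhaust the space and their levels generate the measurable sets, so $T$ has rank one.

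**The spectral measures.** Let $Uf=f\circ T^{-1}$. Let $f_n$ be the indicator of the base of the $n$th tower, normalized in $L^2$. The functions $U^if_n$ ($0\le i<h_n$) are orthonormal, and by construction
$$f_n=P_n(U)f_{n+1}.$$

Fix $r\ge1$, and let $\mu_r$ be the spectral measure of $f_r$. For $n\ge r$ put $Q_n=P_r\cdots P_{n-1}$, so that $f_r=Q_n(U)f_n$. Since $\deg P_n\le h_{n+1}-h_n-1$, induction gives
$$\deg Q_n\le h_n-1-(n-r).$$
By orthonormality,
$$\langle U^if_r,f_r\rangle=\int e(it)|Q_n|^2\,dt\qquad\text{for integers }0\le i\le n-r .$$
Thus $\|Q_n\|_2=1$, and $|Q_n|^2dt\to\mu_r$ weakly.

Since $\deg Q_n<h_n=\ell_n-D_n$, estimate (1) applies to $P_n$ and $Q_n$. It gives
$$\int_{\|t\|\ge2^{-n}}\big||Q_{n+1}|^2-|Q_n|^2\big|\,dt\le2^{-n}.$$
Hence $|Q_n|^2$ converges in $L^1$ on every compact subset of $\mathbb T\setminus\{0\}$.

Theorem 2 also gives $\sum_n\||P_n|^2-1\|_1<\infty$. So the product $\prod_{n\ge r}|P_n|^2$ converges almost everywhere to a finite, strictly positive function $\rho_r$. We conclude that
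$$\mu_r=\rho_r\,dt+\mu_r(\{0\})\,\delta_0,\qquad\rho_r>0\ \text{ a.e.}\tag{15}$$

**Simplicity.** The function $P_r(e(t))$ has finitely many zeros, and it does not vanish at $t=0$. By (15), it is nonzero $\mu_{r+1}$-almost everywhere. So $f_r=P_r(U)f_{r+1}$ and $f_{r+1}$ generate the same closed subspace invariant under $U$ and $U^{-1}$.

This common subspace contains the indicators of all levels of all towers, so it is the whole of $L^2$. Therefore $U$ is unitarily equivalent to multiplication by $e(t)$ on $L^2(\mu_1)$.

The invariant functions correspond to the atom at $0$, so they are exactly the constants. On their orthogonal complement, $U$ is multiplication by $e(t)$ on $L^2(\rho_1dt)$. The functions $e(nt)\rho_1^{-1/2}$ ($n\in\mathbb Z$) form an orthonormal basis of that space and make up a single orbit. Hence $T$ has simple Lebesgue spectrum. ∎

## References

[A] C. Aistleitner, *On a problem of Bourgain concerning the $L^1$-norm of exponential sums*, Math. Z. 275 (2013).

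[BBMST] P. Balister, B. Bollobás, R. Morris, J. Sahasrabudhe, M. Tiba, *Flat Littlewood polynomials exist*, Ann. of Math. 192 (2020).

[BN] E. Beller, D. J. Newman, *An extremal problem for the geometric mean of polynomials*, Proc. Amer. Math. Soc. 39 (1973).

[BKS] J. Bober, O. Klurman, B. Shala, *Distribution of mixed character sums and extremal problems for Littlewood polynomials*, arXiv:2510.06161.

[B] J. Bourgain, *On the spectral type of Ornstein's class one transformations*, Israel J. Math. 84 (1993).

[CN] J. R. Choksi, M. G. Nadkarni, *The maximal spectral type of a rank one transformation*, Canad. Math. Bull. 37 (1994).

[eA1] e. H. el Abdalaoui, *Spectral ergodic Banach problem and flat polynomials*, arXiv:1508.06439.

[eA2] e. H. el Abdalaoui, *$L^1$-flat polynomials and simple Lebesgue spectrum for conservative maps exist: a simple proof*, arXiv:2210.15480.

[eA3] e. H. el Abdalaoui, *OpenAI partially disproves Littlewood's 1961 $L^\alpha$-flat theorem*, arXiv:2610.30797.

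[E] T. Erdélyi, *The asymptotic value of the Mahler measure of the Rudin–Shapiro polynomials*, arXiv:1708.01189.

[Er] P. Erdős, *On a lemma of Littlewood and Offord*, Bull. Amer. Math. Soc. 51 (1945).

[Ka] J.-P. Kahane, *Sur les polynômes à coefficients unimodulaires*, Bull. London Math. Soc. 12 (1980).

[Ki] J. L. King, *Joining-rank and the structure of finite rank mixing transformations*, J. Analyse Math. 51 (1988).

[KR] I. Klemes, K. Reinhold, *Rank one transformations with singular spectral type*, Israel J. Math. 98 (1997).

[Mo] M. J. Mossinghoff, *Mahler's problem and Turyn polynomials*, arXiv:2405.08281.

[O] OpenAI, three manuscripts on flat Littlewood polynomials and a manuscript on a three-torus diffeomorphism with simple Lebesgue spectrum, 2026, github.com/openai/math.

[P] A. A. Prikhod'ko, *On group actions with simple Lebesgue spectrum*, arXiv:1111.0230.

[T] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.
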